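\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\hy}{\hat{y}}
\newcommand{\Ecl}{E^{\mathrm{cl}}}
\DeclareMathOperator{\Sol}{Sol}

\title{Homotopy types of $g$-vector fans}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cluster complex, that is, the simplicial complex underlying the $g$-vector fan, of an arbitrary skew-symmetrizable cluster algebra of rank $n$. We prove that it is homotopy equivalent to the complement in $\mathbb{R}^n$ of the set of non-negative tropical friezes. The cluster variables on which a given tropical frieze is negative span an empty or contractible subcomplex, which extends Harer's theorem on arc complexes to all cluster algebras. We deduce that the cluster complex is contractible if there is no reddening sequence, and that it is always $(m-2)$-connected, where $m$ is the corank of the exchange matrix.
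\end{abstract}
\maketitle

\section{Introduction}

A cluster algebra \cite{FZ02} comes with a simplicial complex, called the cluster complex, whose vertices are the cluster variables and whose maximal simplices are the clusters. Let $B=(b_{ij})$ be an $n\times n$ skew-symmetrizable integer matrix, $\cA(B)$ its cluster algebra with principal coefficients, and $\Delta(B)$ the cluster complex. The $g$-vectors \cite{FZ07} realize the cone over $\Delta(B)$ as a fan in $\R^n$, the $g$-vector fan \cite{GHKK18}.

For weighted orbifolds, Yurikusa \cite{Y23b} proved that this fan is dense in $\R^n$ or in a half space, by approximating the closed laminates which it misses. Denseness forces $B$ to be mutation-finite \cite{Y23a}, so a description valid for every $B$ has to be of another kind. We give one up to homotopy. The homotopy type of $\Delta(B)$ has been determined in the following cases:
\begin{itemize}
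\item in finite type, it is a sphere \cite{CFZ02};
\item in affine type, it is contractible \cite[Theorem A.1]{YZ26};
\item for marked surfaces, it is contractible or homotopy equivalent to a sphere \cite[Section 10]{FST08}. This rests on Harer's contractibility theorem for arc complexes \cite{Har86,Hat91}.
\end{itemize}
See also \cite{QT26} for flows on cluster complexes, and \cite{HL26} for related complexes from surfaces.

A \emph{tropical frieze} (cf.\ \cite{FG09,G13}) is a real-valued function $\delta$ on the set of cluster variables such that
\[
\delta(x_k)+\delta(x_k')=\max\Bigl(\sum_{i=1}^n[b_{ik}]_+\delta(x_i),\ \sum_{i=1}^n[-b_{ik}]_+\delta(x_i)\Bigr)
\]
for every mutation $x_k\mapsto x_k'$ of every seed, where $(b_{ij})$ is the matrix of that seed and $[a]_+=\max(a,0)$. The values on the initial cluster identify the set of tropical friezes with $\R^n$. Let $\cP(B)\subseteq\R^n$ be the set of those which are non-negative on all cluster variables. It is a closed, not necessarily convex, cone. On an unpunctured surface, the intersection numbers of arcs with a simple closed curve give an element of $\cP(B)$. Thus $\cP(B)$ is a general substitute for closed laminates. Our main result says that it accounts for all the topology of $\Delta(B)$.

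\begin{theorem}\label{thm:main}
Let $B$ be any skew-symmetrizable matrix.
\begin{enumerate}
\item For each tropical frieze $\delta$, the full subcomplex $\Delta^{\delta}$ of $\Delta(B)$ on the cluster variables $x$ with $\delta(x)<0$ is empty or contractible.
\item The complex $\Delta(B)$ is homotopy equivalent to $\R^n\setminus\cP(B)$.
\end{enumerate}
\end{theorem}

For a closed surface with one puncture, the constant function $-1$ is a tropical frieze, and (1) is then Harer's theorem.

We say that $B$ has a \emph{reddening sequence} if there are seeds $t$ and $t'$ such that all $c$-vectors of $t'$ with respect to $t$ are non-positive. We denote the join of spaces by $\ast$.

\begin{theorem}\label{thm:types}
Let $m=n-\operatorname{rank}B$.
\begin{enumerate}
\item If $B$ has no reddening sequence, then $\Delta(B)$ is contractible.
\item If $B$ has a reddening sequence, then $\Delta(B)\simeq S^{m-1}\ast Y$ for a possibly empty open subset $Y$ of $S^{n-m-1}$.
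\item If $B$ has a reddening sequence and its Donaldson--Thomas transformation is an involution, then $\Delta(B)\simeq S^{m-1}$.
\end{enumerate}
In particular, $\Delta(B)$ is $(m-2)$-connected for every $B$.
\end{theorem}

Part (3) applies to moduli spaces of higher rank local systems on punctured surfaces (Example \ref{ex:higher}). We do not compute $\cP(B)$ in general, and we leave open whether $\Delta(B)$ is always contractible or homotopy equivalent to a sphere.

On a surface, arc complexes are contracted by surgeries which remove crossings. Our replacement for surgery is the following statement, together with a continuous version of it.

\begin{theorem}\label{thm:term}
Let $u$ be any product of cluster variables of $\cA(B)$. Then there are a seed $t$ and an integer $\ell\ge1$ such that some term of the Laurent expansion of $u^{\ell}$ in $t$ has no cluster variable in its denominator.
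\end{theorem}

To find this term, we regard the Newton polytope of $u$, equipped with a compatible skew-symmetric form, as a symmetric zero-sum game. Its optimal strategies, which we call equilibria, turn out to be independent of the seed. We show by a continuity argument and induction on $n$ that one of them is a cluster monomial with real exponents. Two ingredients come from earlier work: the truncation of cluster variables, which is based on \cite{CL20,M16}, and Cao's $F$-invariant \cite{C23}.

Section \ref{sec:eq} develops the theory of equilibria and proves Theorem \ref{thm:term}. Section \ref{sec:top} derives Theorems \ref{thm:main} and \ref{thm:types} and gives examples.

\section{Equilibria of products of cluster variables}\label{sec:eq}

\subsection{Cluster algebras}

For the induction we need more general coefficients than principal ones. Let $N\ge n\ge0$, and let $\cA$ be a skew-symmetrizable cluster algebra of geometric type. Its seeds are indexed by the vertices $t$ of the $n$-regular tree. The seed $t$ has cluster variables $x_{1;t},\dots,x_{n;t}$, frozen variables $x_{n+1},\dots,x_N$, and an $N\times n$ matrix $\tB_t$ with upper square part $B_t$ and columns $b_{k;t}$. We write $x_t^p$ for the Laurent monomial with exponent $p$, and put $\hy_{k;t}=x_t^{b_{k;t}}$.

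We assume that each seed carries an invertible skew-symmetric $N\times N$ matrix $\Lambda_t$ with
\begin{equation}\label{eq:compatible}
\Lambda_t\tB_t=\begin{bmatrix}D\\0\end{bmatrix},\qquad D=\operatorname{diag}(d_1,\dots,d_n),\quad d_k>0,
\end{equation}
and that $\Lambda_{t'}=M_{\pm}^{\mathsf T}\Lambda_tM_{\pm}$ for $t'=\mu_kt$. Here $M_\pm$ is the identity matrix with its $k$-th column replaced by $-e_k+[\pm b_{k;t}]_+$, so that $M_\pm^2=1$. This rule is independent of the sign and preserves \eqref{eq:compatible} by \cite[Section 3]{BZ05}. For $\cA(B)$, with $DB$ skew-symmetric, we take at the initial seed
\[
\tB=\begin{bmatrix}B\\I\end{bmatrix},\qquad \Lambda=\begin{bmatrix}0&D\\-D&DB\end{bmatrix}.
\]
The assumption is preserved by freezing a cluster variable, and by replacing $(\tB_t,\Lambda_t)$ with $(-\tB_t,-\Lambda_t)$.

Two cluster variables are \emph{compatible} if some cluster contains both. We use the following known results.

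\begin{theorem}\label{thm:known}
Let $t$ be a seed.
\begin{enumerate}
\item \cite{FZ07,GHKK18} Each cluster variable has the form $x=x_t^{g}F(\hy_{1;t},\dots,\hy_{n;t})$, where the $F$-polynomial $F(y_1,\dots,y_n)$ has non-negative coefficients and constant term $1$, and $(g_1,\dots,g_n)$ is the $g$-vector. Cluster monomials are determined by their $g$-vectors up to frozen factors. Every $c$-vector is non-zero, and is non-negative or non-positive.
\item \cite[Section 7]{CL20} Any set of pairwise compatible cluster variables is contained in a cluster.
\item Let $x$ be as in (1) and $I=\{1,\dots,n\}\setminus\{k\}$. Then $(g_i)_{i\in I}$ and $F|_{y_k=0}$ are the $g$-vector and the $F$-polynomial of a cluster monomial for the principal submatrix $B_I$ of $B_t$.
\end{enumerate}
\end{theorem}

We recall how (3) is obtained; see also the freezing operators of \cite{Q24}. A cluster monomial with $g$-vector $(g_i)_{i\in I}$ exists by \cite[Theorem 4.8]{CL20}. The $F$-polynomials of cluster monomials are sums over broken lines \cite[Theorem 4.9]{GHKK18}. The broken lines contributing to $F|_{y_k=0}$ are those which bend only at walls whose normal vectors are supported on $I$. These walls form the pull-back of the scattering diagram of $B_I$ (see \cite[Theorem 33]{M16} and the proof of \cite[Theorem 4.8]{CL20}). Hence the two polynomials agree.

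We also note that, in (1),
\begin{equation}\label{eq:power}
\text{if $g_k<0$, then $F$ has a term $y_k^j$ with $j>0$.}
\end{equation}
Indeed, $x$ is a Laurent polynomial in $\mu_kt$ and $\tB_t$ has rank $n$, so $F(0,\dots,y_k,\dots,0)$ is divisible by $(1+y_k)^{-g_k}$.

\subsection{Tropical points and equilibria}

A \emph{tropical point} is a real-valued function $\delta$ on the cluster variables and frozen variables which satisfies the relations in the introduction, with the sums running over $1\le i\le N$. The tropical friezes are the tropical points vanishing on the frozen variables. Let $\delta^t\in\R^N$ be the vector of values of $\delta$ on the seed $t$, and let $P_t(x)\subset\R^N$ be the Newton polytope of the Laurent expansion of $x$ in $t$. The map $\delta\mapsto\delta^t$ is a bijection onto $\R^N$, which we call the \emph{chart} $t$. Its inverse is given by
\[
\delta(x)=\max_{p\in P_t(x)}\langle\delta^t,p\rangle,
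\]
because no cancellation occurs in the exchange relations. Changes of charts are piecewise linear homeomorphisms. We put $\theta^t(\delta)=\Lambda_t^{-1}\delta^t$. Skew-symmetry and \eqref{eq:compatible} give
\begin{equation}\label{eq:basic}
\langle\delta^t,\theta^t(\eta)\rangle=-\langle\eta^t,\theta^t(\delta)\rangle,\qquad
\delta(\hy_{k;t}):=\langle\delta^t,b_{k;t}\rangle=-d_k\,\theta^t(\delta)_k.
\end{equation}

A \emph{formal monomial} is a finite formal product $u=\prod_xx^{a_x}$, where $a_x\in\R_{\ge0}$ for cluster variables and $a_x\in\R$ for frozen variables. It is a formal monomial \emph{in} a set $X$ of cluster variables if all its cluster variables belong to $X$. We put
\[
\delta(u)=\sum_xa_x\delta(x),\qquad P_t(u)=\sum_xa_xP_t(x).
\]
In the chart $t$, the function $\delta\mapsto\delta(u)$ is the support function of $P_t(u)$. In particular, it is convex in every chart. Let $P_t^\delta(u)=\sum_xa_xP_t^\delta(x)$ be the face of $P_t(u)$ on which $\delta^t$ is maximal. This is the set of subgradients of the support function at $\delta^t$.

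\begin{definition}
A tropical point $\delta$ is an \emph{equilibrium} of $u$ if $\theta^t(\delta)\in P_t^\delta(u)$. We denote the set of equilibria of $u$ by $E(u)$.
\end{definition}

\begin{lemma}\label{lem:independent}
The set $E(u)$ does not depend on the seed $t$.
\end{lemma}

\begin{proof}
Let $t'=\mu_kt$, and choose a sign with $\pm\delta(\hy_{k;t})\ge0$. Then $\delta^{t'}=M_\pm^{\mathsf T}\delta^t$, and so $\theta^{t'}(\delta)=M_\pm\theta^t(\delta)$. We claim that
\[
\langle\eta^{t'},\theta^{t'}(\delta)\rangle=\langle\eta^t,\theta^t(\delta)\rangle
\]
for all $\eta$ near $\delta$. If $\delta(\hy_{k;t})\neq0$, this holds because $\eta^{t'}=M_\pm^{\mathsf T}\eta^t$ near $\delta$. Otherwise $\theta^t(\delta)_k=0$ by \eqref{eq:basic}. Then $\theta^{t'}(\delta)=\theta^t(\delta)$, and the claim holds because $\eta^{t}$ and $\eta^{t'}$ differ only in the $k$-th entry. Being a subgradient of a convex function is a local condition, so the lemma follows.
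\end{proof}

We have $\langle\delta^t,\theta^t(\delta)\rangle=0$. Hence $\delta\in E(u)$ if and only if $\theta^t(\delta)\in P_t(u)$ and $\delta(u)\le0$, and in this case $\delta(u)=0$. It follows that $E(u)$ is compact, and convex in every chart. By \eqref{eq:basic}, we also have
\begin{equation}\label{eq:monotone}
\delta(u')+\delta'(u)\ge\langle\delta^t,\theta^t(\delta')\rangle+\langle\delta'^{\,t},\theta^t(\delta)\rangle=0
\qquad(\delta\in E(u),\ \delta'\in E(u')).
\end{equation}

\begin{example}
If $x_k$ and $x'_k$ are exchanged by a mutation of $t$, then $P_t(x_kx'_k)$ is the segment joining the exponents of the two monomials in the exchange relation. It is parallel to $b_{k;t}$, and the $k$-th coordinate vanishes on it. By \eqref{eq:basic}, each of its points gives an equilibrium. Thus equilibria need not be unique.
\end{example}

\subsection{Cluster points}

A \emph{real cluster monomial} is a formal monomial $v$ in a single cluster. If $v=x_t^p$, then $P_t(v)=\{p\}$. So $v$ has exactly one equilibrium $\delta_v$, given by $\theta^t(\delta_v)=p$. We call $\delta_v$ a \emph{cluster point}, and write $\Ecl(u)$ for the set of cluster points in $E(u)$. The cluster points coming from the seed $t$ form the closed cone
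\[
C_t=\{\delta\mid\delta(\hy_{k;t})\le0\text{ for }1\le k\le n\}.
\]
For $\delta\in C_t$ and $x=x_t^gF(\hy_t)$, we have $\delta(x)=\langle\delta^t,g\rangle$. Hence all changes of charts are linear on $C_t$. Computing in a seed containing $v$, we see that
\begin{equation}\label{eq:dominate}
\text{if $\delta_v\in E(u)$, then $\eta(v)\le\eta(u)$ for all tropical points $\eta$.}
\end{equation}

Let $z=x_{k;t}$, and let $\cA'$ be obtained from the seed $t$ by freezing $z$. We identify the tropical points of $\cA$ and $\cA'$ through the chart $t$. For a cluster variable $x=x_t^gF(\hy_t)$ of $\cA$, put
\[
\overline{x}=x_t^g\,F|_{y_k=0}(\hy_t).
\]
By Theorem \ref{thm:known}(3), this is a cluster monomial of $\cA'$ times a Laurent monomial in $z$ and the frozen variables. We extend $x\mapsto\overline x$ multiplicatively to formal monomials, fixing the frozen variables.

We have $\delta_z(\hy_{k;t})<0$ and $\delta_z(\hy_{i;t})=0$ for $i\ne k$. So all variables of $\cA'$ are homogeneous for the grading given by $\delta_z^t$, and $\overline{x}$ is the homogeneous component of $x$ of top degree. Therefore
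\begin{equation}\label{eq:face}
P_s^{\delta_z}(x)=P_s(\overline{x})\quad\text{for every seed $s$ of $\cA'$.}
\end{equation}

The sum in the next lemma is, up to conventions, the $F$-invariant. The lemma is a version with real exponents of Cao's criterion \cite{C23}.

\begin{lemma}\label{lem:compatible}
Let $v$ and $v'$ be real cluster monomials with $\delta_v(v')+\delta_{v'}(v)\le0$. Then $vv'$ is a real cluster monomial. In particular, $v$ is determined by $\delta_v$.
\end{lemma}

\begin{proof}
The sum $\delta_v(v')+\delta_{v'}(v)$ is bilinear in the exponents of $v$ and $v'$. Frozen variables contribute zero by \eqref{eq:basic}, and each pair of cluster variables contributes a non-negative amount by \eqref{eq:monotone}. By Theorem \ref{thm:known}(2), it suffices to show that cluster variables $z,x$ with $\delta_z(x)+\delta_x(z)=0$ are compatible.

Freeze $z$, and take a seed $s$ of $\cA'$ in which $\overline{x}$ is a real cluster monomial. Write $z=x_{k;s}$ and $x=x_s^gF(\hy_s)$. By \eqref{eq:face}, we have $P_s^{\delta_z}(x)=\{g\}$, and $g_i\ge0$ for all $i\le n$ with $i\ne k$. The point $\theta^s(\delta_x)$ lies in $P_s(x)$ and satisfies
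\[
\langle\delta_z^s,\theta^s(\delta_x)\rangle=-\delta_x(z)=\delta_z(x).
\]
So it equals $g$. If $g_k<0$, then $\delta_x(\hy_{k;s})>0$ by \eqref{eq:basic}, and \eqref{eq:power} contradicts $g\in P_s^{\delta_x}(x)$. Thus $x$ has the $g$-vector of a cluster monomial of $s$, and so it belongs to $s$.

If $\delta_v=\delta_{v'}$, then the sum vanishes. So $v$ and $v'$ lie in a common seed, where they have the same exponents.
\end{proof}

The next proposition confines our arguments to a finite part of the cluster complex.

\begin{proposition}\label{prop:finite}
Let $X$ be a finite set of cluster variables.
\begin{enumerate}
\item The sets $\Ecl(u)$, for all formal monomials $u$ in $X$, are covered by finitely many cones $C_t$.
\item Each $\Ecl(u)$ is compact, and convex in every chart.
\item Let $u_j$ be formal monomials in $X$ whose exponents converge to those of $u$, and let $\delta_j\in E(u_j)$. Then $(\delta_j)$ is bounded and its limit points lie in $E(u)$. If moreover $\delta_j=\delta_{v_j}$ are cluster points converging to $\delta$, then $\delta=\delta_v$ is a cluster point, and the exponents of $v_j$ converge to those of $v$.
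\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix a seed $t$, and call $(P_t^\delta(x))_{x\in X}$ the type of $\delta$. There are finitely many types. Suppose that $\delta_v\in E(u)$ and $\delta_{v'}\in E(u')$ have the same type. Then $\theta^t(\delta_{v'})\in P_t^{\delta_v}(u')$ and $\theta^t(\delta_v)\in P_t^{\delta_{v'}}(u)$. By \eqref{eq:dominate} and \eqref{eq:basic},
\[
\delta_v(v')+\delta_{v'}(v)\le\delta_v(u')+\delta_{v'}(u)
=\langle\delta_v^t,\theta^t(\delta_{v'})\rangle+\langle\delta_{v'}^t,\theta^t(\delta_v)\rangle=0.
\]
By Lemma \ref{lem:compatible} and Theorem \ref{thm:known}(2), all cluster variables occurring for a given type lie in one cluster.

(2) If $\delta_v,\delta_{v'}\in E(u)$, then $\delta_v(v')\le\delta_v(u)=0$ and likewise $\delta_{v'}(v)\le0$. As in (1), we get $\Ecl(u)=E(u)\cap C_t$ for a single seed $t$. Both sets are closed, and convex in every chart.

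(3) The conditions $\theta^t(\delta_j)\in P_t(u_j)$ and $\delta_j(u_j)=0$ bound $\delta_j$ and pass to the limit. The map $\delta_v\mapsto v$ is well defined by Lemma \ref{lem:compatible} and linear on each $C_t$. So it is continuous on the finite union of closed cones given by (1).
\end{proof}

\subsection{Regularization}

To deal with non-uniqueness, we use a form of the usual regularization of monotone problems. Fix an increasing homeomorphism $\psi:\R\to(0,1)$. Given formal monomials $u$ and $w=(w_1,\dots,w_r)$ and a number $\varepsilon\ge0$, put
\[
u[\delta]=u\prod_{i=1}^rw_i^{\varepsilon\psi(\delta(w_i))},\qquad
\Sol(u,w,\varepsilon)=\{\delta\mid\delta\in E(u[\delta])\}.
\]

\begin{lemma}\label{lem:regular}
Let $\varepsilon>0$.
\begin{enumerate}
\item The set $\Sol(u,w,\varepsilon)$ is convex in every chart.
\item If $w$ is a cluster, then it has at most one element.
\item If $\Ecl(u\prod_iw_i^{a_i})\neq\emptyset$ for all $a\in[0,\varepsilon]^r$, then it contains a cluster point.
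\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta,\delta'\in\Sol(u,w,\varepsilon)$. Since $\delta(u[\delta])=\delta'(u[\delta'])=0$, the inequality \eqref{eq:monotone} reads
\[
\sum_i\bigl(\psi(\delta(w_i))-\psi(\delta'(w_i))\bigr)\bigl(\delta(w_i)-\delta'(w_i)\bigr)\le0.
\]
Hence $\delta(w_i)=\delta'(w_i)$ for all $i$, and $\delta,\delta'$ are equilibria of the same $u'=u[\delta]$.

(1) In any chart, the segment from $\delta$ to $\delta'$ lies in $E(u')$, so $\eta(u')=0$ on it. The function $\eta(u')$ is a combination with positive coefficients of the convex functions $\eta(u)$ and $\eta(w_i)$. Thus each $\eta(w_i)$ is affine on the segment, and hence constant. So $u[\eta]=u'$ on the segment.

(2) Let $w$ be the cluster of $t$. The polytope $P_t(u')$ lies in a translate of the image of $\tB_t$. So $\theta^t(\delta)-\theta^t(\delta')$ is in this image, and $\delta,\delta'$ agree on the frozen variables by \eqref{eq:compatible}. They also agree on $w$.

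(3) In a fixed chart, take a closed ball $\mathbb{B}$ containing $E(u\prod_iw_i^{a_i})$ for all $a\in[0,\varepsilon]^r$. Consider the set-valued map
\[
(a,\delta)\longmapsto\bigl\{\bigl(\varepsilon\psi(\delta(w_i))\bigr)_i\bigr\}\times\Ecl\Bigl(u\prod_iw_i^{a_i}\Bigr)
\]
on $[0,\varepsilon]^r\times\mathbb{B}$. Its values are non-empty, and by Proposition \ref{prop:finite} they are convex and its graph is closed. Kakutani's fixed point theorem gives the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:term}}

We prove the following more precise statement.

\begin{theorem}\label{thm:existence}
Every formal monomial $u$ has an equilibrium which is a cluster point.
\end{theorem}

\begin{proof}
We use induction on $n$. Suppose first that, for some seed $t$, the polytope $P_t(u)$ contains a point $p$ with $p_1=\dots=p_n=0$. Then $\delta^t=\Lambda_tp$ defines a cluster point. By \eqref{eq:basic}, $\delta^t$ is constant on $P_t(u)$, so $\delta\in E(u)$. This covers $n=0$.

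Otherwise, we separate $P_t(u)$ from the subspace $p_1=\dots=p_n=0$, and obtain a tropical frieze $\eta$ with $\eta(u)<0$. Choose a cluster variable $z$ with $\eta(z)<0$ and a cluster $w$ containing $z$. For $\lambda\in[0,1]$, put $u_\lambda=z^{1-\lambda}u^{\lambda}$. Choose $\varepsilon>0$ so small that
\begin{equation}\label{eq:negative}
\eta(u_\lambda[\delta])<0\quad\text{for all $\lambda$ and $\delta$.}
\end{equation}
Let $X$ consist of $w$ and the cluster variables of $u$. Let $J$ be the set of $\lambda$ for which $\Sol(u_\lambda,w,\varepsilon)$ contains a cluster point. We have $0\in J$ by Lemma \ref{lem:regular}(3), and $J$ is closed by Proposition \ref{prop:finite}(3).

We show that $J$ is open. Let $\lambda_0\in J$, with cluster point $\delta_v$ and $v=x_t^p$. By \eqref{eq:dominate} and \eqref{eq:negative}, we have $\eta(v)<0$. Since $\eta$ vanishes on the frozen variables, $p_k>0$ for some $k\le n$. Let $\cA'$ be obtained by freezing $x_{k;t}$.

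We have $\delta_v(\hy_{k;t})<0$ and $\delta_v(\hy_{i;t})\le0$ for all $i$. So, for each $x\in X$, the terms of $x$ which do not occur in $\overline{x}$ have $\delta_v$-degree less than $\delta_v(x)$. Hence there is a neighborhood $V$ of $\delta_v$ such that $P_t^\delta(x)=P_t^\delta(\overline{x})$ for all $\delta\in V$ and $x\in X$. This gives
\begin{equation}\label{eq:local}
\Sol(u_\lambda,w,\varepsilon)\cap V=\Sol(\overline{u_\lambda},\overline{w},\varepsilon)\cap V
\end{equation}
for all $\lambda$, where the right-hand side is formed in $\cA'$. By Lemma \ref{lem:regular}(2) for $\cA$, the point $\delta_v$ is isolated in $\Sol(\overline{u_{\lambda_0}},\overline{w},\varepsilon)$. By Lemma \ref{lem:regular}(1) for $\cA'$, it is the only point of this set.

By induction and Lemma \ref{lem:regular}(3), each $\Sol(\overline{u_\lambda},\overline{w},\varepsilon)$ contains a cluster point $\delta_{v_\lambda}$ of $\cA'$. By Proposition \ref{prop:finite}(3) for $\cA'$ and the uniqueness just shown, we have $\delta_{v_\lambda}\to\delta_v$ and $v_\lambda\to v$ as $\lambda\to\lambda_0$. So, for $\lambda$ near $\lambda_0$, the point $\delta_{v_\lambda}$ lies in $V$ and the exponent of $x_{k;t}$ in $v_\lambda$ is positive. Then $\delta_{v_\lambda}$ is a cluster point of $\cA$, and $\lambda\in J$ by \eqref{eq:local}.

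Thus $1\in J$ for all small $\varepsilon>0$. Letting $\varepsilon\to0$ and applying Proposition \ref{prop:finite}(3), we obtain an element of $\Ecl(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:term}]
By Theorem \ref{thm:existence}, the rational polytope $\{p\in P_t(u)\mid p_1,\dots,p_n\ge0\}$ is non-empty for some $t$. Take a rational point $p$ in it. Then, for some $\ell\ge1$, the vector $\ell p$ is a sum of $\ell$ exponents of $u$. Since all coefficients of $u$ are non-negative, $x_t^{\ell p}$ occurs in $u^\ell$.
\end{proof}

\section{Homotopy types of $g$-vector fans}\label{sec:top}

From now on, $\cA=\cA(B)$, $\Delta=\Delta(B)$ and $\cP=\cP(B)$. We identify a point of $\Delta$ with the real cluster monomial whose exponents are its barycentric coordinates.

We use the following consequence of \cite[Lemma 2.2]{W05}, which says that a Serre microfibration with weakly contractible fibers is a Serre fibration.

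\begin{lemma}\label{lem:fibers}
Let $U$ be an open subset of a product $Z\times Z'$. If every non-empty fiber of the projection $U\to Z$ is contractible, then the projection is a weak homotopy equivalence onto its image.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of the first assertion]
Let $\eta$ be a tropical frieze, and let $L$ be a non-empty finite subcomplex of $\Delta^\eta$. By Whitehead's theorem, it suffices to show that the inclusion $L\to\Delta^\eta$ is null-homotopic.

Let $T$ be the full simplex on the vertices of $L$. We regard its points as formal monomials $u$, and they satisfy $\eta(u)<0$. Fix a cluster $w$. Choose $\varepsilon_0>0$ such that $\eta(u[\delta])<0$ for all $u\in T$, all $\varepsilon\le\varepsilon_0$ and all $\delta$. Put
\[
Z=(L\times[0,\varepsilon_0])\cup(T\times\{\varepsilon_0\}).
\]
For $(u,\varepsilon)\in Z$, the set $\Sol(u,w,\varepsilon)$ consists of a single cluster point $\delta_{v(u,\varepsilon)}$. For $\varepsilon>0$, this follows from Theorem \ref{thm:existence} and Lemma \ref{lem:regular}. For $\varepsilon=0$, it holds with $v(u,0)=u$, since $u$ is a real cluster monomial. By uniqueness and Proposition \ref{prop:finite}, the monomials $v(u,\varepsilon)$ involve finitely many variables in total and depend continuously on $(u,\varepsilon)$.

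By \eqref{eq:dominate}, we have $\eta(v(u,\varepsilon))<0$. So some vertex of $\Delta^\eta$ has a positive exponent in $v(u,\varepsilon)$. Delete from $v(u,\varepsilon)$ all variables which are not vertices of $\Delta^\eta$, and rescale the exponents to have sum $1$. This defines a continuous map $Z\to\Delta^\eta$ which restricts to the inclusion on $L\times\{0\}$. Since $Z$ is contractible, the inclusion is null-homotopic.
\end{proof}

\begin{proof}[Proof of the second assertion]
Consider the open set
\[
U=\{(\delta,v)\in\R^n\times\Delta\mid\delta(v)<0\}.
\]
Its fiber over $v\in\Delta$ is convex. It is non-empty, because a tropical frieze can take arbitrary values on a cluster. The fiber over $\delta$ is non-empty if and only if $\delta\notin\cP$. In this case it deformation retracts onto $\Delta^\delta$, by decreasing the barycentric coordinates of the other vertices. So it is contractible by the first assertion. Lemma \ref{lem:fibers} gives weak homotopy equivalences $\Delta\leftarrow U\to\R^n\setminus\cP$, and both ends have the homotopy type of CW complexes.
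\end{proof}

\subsection{Proof of Theorem \ref{thm:types}}

For the first assertion we need a point from which to contract $\R^n\setminus\cP$.

\begin{lemma}\label{lem:nonpositive}
If $B$ has no reddening sequence, then there is a non-zero tropical frieze which is non-positive on all cluster variables.
\end{lemma}

\begin{proof}
Suppose that there is no such frieze. For a finite set $X$ of cluster variables containing a cluster, and a tropical point $\delta$, put
\[
N_X(\delta)=\{\eta\mid\eta\le\delta\text{ on $X$, and }\eta=\delta\text{ on the frozen variables}\}.
\]
In any chart, this is a polyhedron with recession cone $N_X(0)$. We call $\delta$ \emph{$X$-minimal} if $N_X(\delta)=\{\delta\}$. By compactness of the unit sphere, $0$ is $X$-minimal for all sufficiently large $X$. We only consider such $X$.

We claim that an $X$-minimal point $\delta$ lies in $\Ecl(u')$ for some formal monomial $u'$ in $X$. Let $w\subseteq X$ be the cluster of a seed $t$. Suppose that $\zeta\in\R^N$ has zero frozen entries and is non-positive on $P_t^\delta(x)$ for all $x\in X$. Then $\delta^t+c\zeta$ belongs to $N_X(\delta)$ for small $c>0$, so $\zeta=0$. Therefore these faces, together with $\pm e_{n+1},\dots,\pm e_N$, positively span $\R^N$. So there is a formal monomial $u$ in $X$ with
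\[
\theta^t(\delta)-\sum_{i=1}^n\psi(\delta(w_i))e_i\in P_t^\delta(u),
\]
that is, $\delta\in\Sol(u,w,1)$. By Theorem \ref{thm:existence} and Lemma \ref{lem:regular}, $\delta$ is a cluster point. This proves the claim.

Replacing $(\tB_t,\Lambda_t)$ with $(-\tB_t,-\Lambda_t)$ changes neither the cluster variables nor the tropical points, and inverts each $\hy_{k;t}$. So an $X$-minimal point is also a cluster point for this opposite structure. We call the corresponding real cluster monomial its \emph{opposite monomial}.

Among the points which are $X$-minimal for some $X$, choose $\delta$ whose opposite monomial involves the largest number of cluster variables. Take seeds $t$ and $t'$ with $\delta(\hy_{k;t})\le0\le\delta(\hy_{k;t'})$ for all $k$, and enlarge $X$ to contain both clusters. Choose $\delta_j\to\delta$ with $\delta_j(\hy_{k;t})<0$ for all $k$. Let $\eta_j$ minimize $\sum_{x\in X}\eta(x)$ on the polytope $N_X(\delta_j)$. Then $\eta_j$ is $X$-minimal. The sequence $(\eta_j)$ is bounded since $N_X(0)=\{0\}$, and it converges to $\delta$ since $N_X(\delta)=\{\delta\}$. By the claim and Proposition \ref{prop:finite}(1), it lies in finitely many cones of the opposite structure. So the opposite monomials of $\eta_j$ converge to that of $\delta$. By the choice of $\delta$, they involve the same cluster variables for large $j$. Fix such a $j$. Then $\eta_j(\hy_{k;t'})\ge0$ for all $k$.

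For $s\in\{t,t'\}$, it follows from \eqref{eq:compatible} that $\theta^s(\delta_j)=\theta^s(\eta_j)+\tB_sa_s$ with $a_s\in\R_{\ge0}^n$. By skew-symmetry of $\Lambda_s$,
\[
\omega_s:=\langle\eta_j^s,\theta^s(\delta_j)\rangle=\langle\eta_j^s,\tB_sa_s\rangle=\langle\delta_j^s,\tB_sa_s\rangle.
\]
Thus $\omega_{t'}\ge0$, and $\omega_t<0$ unless $a_t=0$. On the other hand, $\delta_j=\delta_v$ for a real cluster monomial $v$ of the seed $t$. Since $\theta^{t'}(\delta_j)\in P_{t'}(v)$, we have $\omega_t=\eta_j(v)\ge\omega_{t'}$. Hence $a_t=0$ and $\delta_j=\eta_j$.

We have shown that $\delta_j(\hy_{k;t})<0\le\delta_j(\hy_{k;t'})$ for all $k$. Let $(c_{ik})_i$ be the $k$-th $c$-vector of $t'$ with respect to $t$. By \cite[Proposition 3.13]{FZ07}, $\hy_{k;t'}$ is the product of $\prod_i\hy_{i;t}^{c_{ik}}$ and powers of $F$-polynomials in $\hy_t$. So $\delta_j(\hy_{k;t'})=\sum_ic_{ik}\delta_j(\hy_{i;t})$. By Theorem \ref{thm:known}(1), all these $c$-vectors are non-positive, and $B$ has a reddening sequence.
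\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:types}]
(1) Take $\delta_0$ as in Lemma \ref{lem:nonpositive}; it does not lie in $\cP$. If $\delta(x)<0$, then by convexity $(1-\lambda)\delta+\lambda\delta_0$ is negative on $x$ for $0\le\lambda<1$. So $\R^n\setminus\cP$ is star-shaped, and Theorem \ref{thm:main}(2) applies.

(2) Let $K=\{\kappa\in\R^n\mid\kappa^{\mathsf T}B=0\}$, a space of dimension $m$. It consists of the tropical friezes vanishing on all $\hy_{k;t}$ for one, and hence every, seed $t$. For $\kappa\in K$, the value $\kappa(x)$ is the pairing of $\kappa$ with the $g$-vector of $x$, and $(\delta+\kappa)(x)=\delta(x)+\kappa(x)$. A reddening sequence gives a cluster with $g$-vectors $-e_1,\dots,-e_n$ with respect to some seed \cite{NZ12}. So $\cP\cap K=\{0\}$. It follows that the image $\overline{\cP}$ of $\cP$ in $\R^n/K$ is a closed cone, and that the sets
\[
K_\delta=\{\kappa\in K\mid\delta+\kappa\in\cP\}
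\]
are compact, convex and locally uniformly bounded in $\delta$. Hence
\[
U=\{(\delta,\phi)\in\R^n\times K^*\mid\phi<0\text{ on }K_\delta\}
\]
is open. Its projection to $\R^n$ has convex fibers, and has image $\R^n\setminus\cP$ by the separation theorem. Its projection to $(\R^n/K)\times K^*$ also has convex fibers, and the image is the complement of $\overline{\cP}\times\{0\}$. This complement is homotopy equivalent to $S^{m-1}\ast Y$, where $Y$ is the complement of $\overline{\cP}$ in the unit sphere of $\R^n/K$. Now apply Lemma \ref{lem:fibers} and Theorem \ref{thm:main}(2).

(3) The Donaldson--Thomas transformation $\sigma$ is an automorphism of the cluster algebra without coefficients. For every seed $t$, it sends $x_{k;t}$ to the cluster variable with $g$-vector $-e_k$ with respect to $t$, and $\sigma^{-1}$ is the corresponding automorphism for $-B$ (see \cite{GS18}). Assume that $\sigma=\sigma^{-1}$. We show that $Y$ is empty.

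Suppose that $K_\delta=\emptyset$. Since $\cP\cap K=\{0\}$, finitely many of the inequalities $\delta(x)+\kappa(x)\ge0$ already define a compact subset of $K$. So finitely many of them are inconsistent. By Farkas' lemma, there is a formal monomial $u$ with $\delta(u)<0$ and $\kappa(u)=0$ for all $\kappa\in K$. By Theorem \ref{thm:existence} and \eqref{eq:dominate}, some real cluster monomial $v=x_t^p$ has the same two properties. Thus $p_k>0$ for some $k\le n$, and $(p_1,\dots,p_n)=B_ta$ for some $a\in\R^n$.

By \eqref{eq:compatible} and \eqref{eq:basic}, $\zeta^t=\Lambda_t\tB_ta$ defines a tropical frieze with $\zeta(\hy_{i;t})=-d_ip_i\le0$ for all $i$. Since $\sigma=\sigma^{-1}$, we have
\[
\sigma(x_{k;t})=x_{k;t}^{-1}F(\hy_t)=x_{k;t}^{-1}F'(\hy_t^{-1})
\]
for $F$-polynomials $F$ and $F'$ of $B_t$ and $-B_t$. The first expression gives $\zeta(\sigma(x_{k;t}))=-\zeta(x_{k;t})$. The second gives $\zeta(\sigma(x_{k;t}))>-\zeta(x_{k;t})$, because $F'$ has a term $y_k^j$ with $j>0$ by \eqref{eq:power}. This is a contradiction.
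\end{proof}

\subsection{Examples}

\begin{example}
Let $B=\left[\begin{smallmatrix}0&-1\\4&0\end{smallmatrix}\right]$, which comes from a monogon with two orbifold points. The cluster variables $x_i$ $(i\in\mathbb{Z})$ form a line. For $\delta\in\cP$, put $a_i=\delta(x_i)/2$ for odd $i$ and $a_i=\delta(x_i)$ for even $i$. Then $a_{i-1}+a_{i+1}=2a_i$ and $a_i\ge0$ for all $i$, so $(a_i)$ is constant. Thus $\cP$ is the ray through $(2,1)$, and its complement is contractible, as is $\Delta$. The orbifold has exactly one closed laminate \cite{Y23b}.
\end{example}

\begin{example}
Let $B$ come from a weighted orbifold with empty boundary and exactly one puncture. By \cite{Y23b}, for every initial seed the $g$-vector fan lies in a half space which does not contain the negative orthant. So there is no reddening sequence, and $\Delta(B)$ is contractible.
\end{example}

\begin{example}\label{ex:higher}
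Let $S$ be a surface with empty boundary and $p$ punctures. Let $B$ be the exchange matrix of the moduli space of framed $\mathrm{PGL}_r$-local systems on $S$; it has corank $p(r-1)$. For the pairs $(\mathrm{PGL}_r,S)$ covered by the main theorem of Goncharov and Shen \cite{GS18}, there is a reddening sequence, and the Donaldson--Thomas transformation is the product of two commuting involutions: duality of local systems, and the action of the longest element of the Weyl group at every puncture. Theorem \ref{thm:types}(3) gives
\[
\Delta(B)\simeq S^{p(r-1)-1}.
\]
For $r=2$, this is the result of \cite{FST08} for closed surfaces with at least two punctures.
\end{example}

\begin{thebibliography}{GHKK18}
\bibitem[BZ05]{BZ05} A.~Berenstein and A.~Zelevinsky, Quantum cluster algebras, Adv. Math. 195 (2005).
\bibitem[C23]{C23} P.~Cao, $F$-invariant in cluster algebras, arXiv:2306.11438.
\bibitem[CL20]{CL20} P.~Cao and F.~Li, The enough $g$-pairs property and denominator vectors of cluster algebras, Math. Ann. 377 (2020). We follow the numbering of the arXiv version.
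\bibitem[CFZ02]{CFZ02} F.~Chapoton, S.~Fomin and A.~Zelevinsky, Polytopal realizations of generalized associahedra, Canad. Math. Bull. 45 (2002).
\bibitem[FG09]{FG09} V.~Fock and A.~Goncharov, Cluster ensembles, quantization and the dilogarithm, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[FST08]{FST08} S.~Fomin, M.~Shapiro and D.~Thurston, Cluster algebras and triangulated surfaces I, Acta Math. 201 (2008).
\bibitem[FZ02]{FZ02} S.~Fomin and A.~Zelevinsky, Cluster algebras I: Foundations, J. Amer. Math. Soc. 15 (2002).
\bibitem[FZ07]{FZ07} S.~Fomin and A.~Zelevinsky, Cluster algebras IV: Coefficients, Compos. Math. 143 (2007).
\bibitem[GS18]{GS18} A.~Goncharov and L.~Shen, Donaldson--Thomas transformations of moduli spaces of $G$-local systems, Adv. Math. 327 (2018).
\bibitem[GHKK18]{GHKK18} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, Canonical bases for cluster algebras, J. Amer. Math. Soc. 31 (2018).
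\bibitem[G13]{G13} L.~Guo, On tropical friezes associated with Dynkin diagrams, Int. Math. Res. Not. (2013).
\bibitem[Har86]{Har86} J.~Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, Invent. Math. 84 (1986).
\bibitem[Hat91]{Hat91} A.~Hatcher, On triangulations of surfaces, Topology Appl. 40 (1991).
\bibitem[HL26]{HL26} P.~He and B.~Le, Exchange graphs and $\tau$-tilting complexes of surface rigid algebras, arXiv:2610.41703.
\bibitem[M16]{M16} G.~Muller, The existence of a maximal green sequence is not invariant under quiver mutation, Electron. J. Combin. 23 (2016).
\bibitem[NZ12]{NZ12} T.~Nakanishi and A.~Zelevinsky, On tropical dualities in cluster algebras, Contemp. Math. 565 (2012).
\bibitem[Q24]{Q24} F.~Qin, Analogs of the dual canonical bases for cluster algebras from Lie theory, arXiv:2407.02480.
\bibitem[QT26]{QT26} Y.~Qiu and L.~Tang, X-evolution flows/foliations for cluster algebras: partial Bongartz (co-)completions and acyclicity, arXiv:2611.09155.
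\bibitem[W05]{W05} M.~Weiss, What does the classifying space of a category classify?, Homology Homotopy Appl. 7 (2005).
\bibitem[YZ26]{YZ26} J.~Yan and S.~Zhu, Affine dual braid monoids: finite cores, exceptional cluster complexes, and Koszul resolutions, arXiv:2608.17498.
\bibitem[Y23a]{Y23a} T.~Yurikusa, Acyclic cluster algebras with dense $g$-vector fans, arXiv:2107.13482.
\bibitem[Y23b]{Y23b} T.~Yurikusa, Denseness of $g$-vector cones from weighted orbifolds, arXiv preprint (2023).
\end{thebibliography}

\end{document}
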